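\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{condition}{Condition}
\renewcommand{\thecondition}{(C\arabic{condition})}
\renewcommand{\labelenumi}{(\alph{enumi})}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\bS}{\mathbf S}
\newcommand{\1}{\mathbf 1}
\newcommand{\wmin}{\underline w}

\title{Breiman's Random Forests Converge at a Faster Rate than Single Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper proves that averaging improves the rate of convergence of greedy regression trees. We study Breiman's Random Forests with limited depth, uniform covariates and a smooth regression function that is strictly monotone in each of its $d$ coordinates. For almost every such function, if between $2$ and $d-1$ coordinates are offered at each node, the forest has a polynomially smaller approximation error than any tree with as many leaves as its own trees. For $d\ge11$ its risk is $O(n^{-2/(d+2)-\kappa})$ with $\kappa>0$. In contrast, no honest tree improves on $n^{-2/(d+2)}$, and CART with a polylogarithmic minimum leaf size improves on it by at most a logarithmic factor, however it is pruned. The gain comes from feature subsampling. In the presence of interactions, CART cuts in different coordinates do not commute, so randomizing their order produces grids whose errors cancel.
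\end{abstract}

\section{Introduction}

Random Forests \citep{breiman} are among the most widely used regression methods. A forest averages CART trees \citep{cart}. Each tree is grown on a bootstrap sample and may use only $q$ randomly chosen coordinates at each node, where $q$ is the parameter \texttt{mtry}. In applications the average is usually much more accurate than a single tree.

The available consistency theory does not show this advantage. The theorem of \citet{blum}, which covers CART and several randomized modifications, is proved for one tree and passed to the ensemble by Jensen's inequality. The forest bounds of \citet{chi} and \citet{klutian} are also inherited from single trees. Such an argument shows that a forest is no worse than its trees. It leaves open whether Breiman's forest ever has a better rate of convergence.

For partitions drawn independently of the data, better rates are known \citep{arlot,mourtada}. There the cut points are random by construction, and the errors of mutually shifted grids cancel. It is not clear that anything similar should happen with CART. While the signal dominates the noise, a CART cut is close to the maximizer of a population criterion. In a linear model, for instance, all trees cut near the same dyadic points, and feature subsampling only changes the order in which they do so.

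Our starting point is that in general this order matters. The best cut along one coordinate depends slightly on the extent of the cell in the others. Trees that cut the coordinates in different orders therefore end up with slightly different cell widths, and over many cells their grids drift out of phase. Our contributions are as follows.
\begin{itemize}
\item A tree of depth $k$ has cells of typical width $h=2^{-k/d}$ and squared approximation error at least of order $h^2$. We show that the forest reduces this to $O(h^{2+\gamma})$, with $\gamma>0$, for almost every smooth function that is strictly monotone in each coordinate. The result covers the empirical CART criterion, bootstrap resampling, and the use of the same data for cuts and leaf means.
\item For $d\ge11$ we obtain the risk $O(n^{-2/(d+2)-\kappa})$ with $\kappa>0$. We also prove that honest trees and pruned CART are limited to the exponent $2/(d+2)$ on the same functions. To our knowledge, this is the first separation of rates between Breiman's forest and single trees.
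\item We show that some condition on the function is needed. If it is affine in one coordinate, the error of the forest remains of order $h^2$.
\end{itemize}
The result is qualitative. Our $\gamma$ is very small, and the restriction $d\ge11$ comes from the proof. We treat fixed dimension and trees of limited depth.

We turn to related work. \citet{scornet} and \citet{klutian} proved consistency for additive models. \citet{chi} obtained polynomial rates under the sufficient impurity decrease (SID) condition. These were refined by \citet{mazumder}, and the condition was extended to randomized split candidates by \citet{blum}. Pointwise minimax rates for smoothness at most one were shown for CART by \citet{xu} and for forests with shape-regular leaves by \citet{bettinger}. \citet{vu} derived rates under spectral assumptions on the forest. Lower bounds for honest trees are due to \citet{tan}.

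On the benefit of averaging, \citet{genuer}, \citet{arlot} and \citet{mourtada} treat purely random partitions, and \citet{buhlmann} treat bagged stumps. \citet{mentch}, \citet{curth} and \citet{liu} study the effect of \texttt{mtry} mainly by simulation, and the last two report a reduction of bias. Closest to our setting are \citet{mei24}, who compare trees and forests under the population criterion, and \citet{mei26}, who describe feature-subsampled CART as a process that balances the numbers of cuts. \citet{mei24} obtain explicit expansions for linear models, which belong to the class where we find no gain in order.

\subsection{Organisation of the Paper}
Section~\ref{sec:main} defines the forest, introduces the conditions and states the main theorem. Section~\ref{sec:compare} contains the lower bounds, and Section~\ref{sec:outlook} lists open questions. All proofs are in the appendix.

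\section{Convergence Rate of the Forest}\label{sec:main}

Let $d\ge3$ be fixed. We observe i.i.d.\ pairs $(X_i,Y_i)$ with
\[
Y_i=m(X_i)+\varepsilon_i,\qquad i=1,\dots,n,
\]
and measure the quality of an estimator by $R(\hat m)=\E\int_{[0,1]^d}(\hat m-m)^2\,dx$.

\subsection{The Forest Estimator}
A cell is an axis-parallel box $t\subseteq[0,1]^d$. We write $|t|$ for its volume and $\mu(t)$ for the average of $m$ over $t$. Given a sample, $\#t$ is the number of its points in $t$, counted with multiplicity, and $\hat\mu(t)$ is their mean response. The impurity decrease of an axis-parallel cut of $t$ into $t_1,t_2$, and its empirical version, are
\[
\bS=\frac{|t_1||t_2|}{|t|^2}\big(\mu(t_1)-\mu(t_2)\big)^2,\qquad
\widehat\bS=\frac{\#t_1\,\#t_2}{(\#t)^2}\big(\hat\mu(t_1)-\hat\mu(t_2)\big)^2 .
\]

\begin{definition}[Random Forest]\label{def:forest}
A tree of depth $k$ is grown on a bootstrap sample of size $n$, or on the data themselves. Starting from $[0,1]^d$, apply the following steps to each cell of depth less than $k$.
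\begin{enumerate}
\item Draw a set $J$ of $q$ coordinates uniformly at random, independently of everything else.
\item Among the cuts along coordinates in $J$ that leave sample points on both sides, make one that maximizes $\widehat\bS$. If there is no such cut, the cell is a leaf.
\end{enumerate}
Ties, including the position of a cut between two neighbouring sample points, are resolved by any fixed rule. The tree predicts $\hat\mu(t)$ on each leaf $t$. The forest $\hat m_{k,B}$ is the average of $B$ such trees, grown independently given the data.
\end{definition}

\subsection{Conditions on the Model}

\begin{condition}\label{C1}
$X_i$ is uniform on $[0,1]^d$, and $\varepsilon_i$ is centred, sub-Gaussian and independent of $X_i$.
\end{condition}

\begin{condition}\label{C2}
$m\in C^4([0,1]^d)$, and none of $\partial_1m,\dots,\partial_dm$ vanishes on $[0,1]^d$.
\end{condition}

These conditions imply SID, so consistency is not in question. Independent covariates with smooth positive densities can be reduced to the uniform case by transforming each coordinate. Let $\mathbf e_1,\dots,\mathbf e_d$ be the unit vectors, and put
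\[
\ell_j=\log|\partial_jm|,\qquad \rho_j=\partial_j\ell_j,\qquad
u_j=(\partial_i\rho_j)_{i\ne j},\qquad
v_{ij}=\nabla(\ell_i-\ell_j)-\tfrac23(\rho_i\mathbf e_i-\rho_j\mathbf e_j).
\]

\begin{condition}[Non-degeneracy]\label{C3}
The functions $1/|u_j|$ and $1/|v_{ij}|$, $i\neq j$, are integrable over $[0,1]^d$.
\end{condition}

The vector $u_j$ describes how the best cut along coordinate $j$ depends on the other coordinates. It vanishes identically for additive functions. The condition on $v_{ij}$ prevents two coordinates from having nearly equal impurity decrease over a large region. Both requirements are generic.

\begin{proposition}\label{prop:generic}
Let $m$ satisfy \ref{C2}. For Lebesgue-almost every polynomial $P$ of degree at most three with sufficiently small coefficients, $m+P$ satisfies \ref{C2} and \ref{C3}.
\end{proposition}

\begin{example}[Single-index models]
Let $m(x)=g(\langle b,x\rangle)$ with $g\in C^4$ and all $b_j\neq0$. Suppose that $g'$ does not vanish, and put $\psi=\log|g'|$. Then $\partial_i\rho_j=b_ib_j\psi''$ and $v_{ij}=-\frac23\psi'(b_i\mathbf e_i-b_j\mathbf e_j)$. The conditions hold if $\psi'$ and $\psi''$ have no zeros on the range of $\langle b,x\rangle$. Examples are $(1+x_1+\dots+x_d)^2$ and $\log(1+x_1+\dots+x_d)$.
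\end{example}

\subsection{Main Result}
Throughout, $h=2^{-k/d}$ and
\[
\xi=\frac{(\log n)^{12}}{nh^{d+2}} .
\]
Up to logarithms, $\xi$ is the ratio of the variance of a leaf mean to the variation of $m$ within a leaf.

\begin{theorem}[Risk of the forest]\label{thm:main}
Assume \ref{C1}--\ref{C3} and $2\le q\le d-1$. There is $\gamma=\gamma(m,d,q)\in(0,1/4]$ with the following property. For each $\omega>0$ there is $C$ such that, for all $n\ge2$, all $B\ge1$ and all $k$ with $nh^{d+2}\ge n^\omega$,
\[
R(\hat m_{k,B})\le Ch^2\big(h^\gamma+\xi^{5/32}\big)+\frac{Ch}{B}.
\]
\end{theorem}

The range of $q$ contains the customary choice $\lfloor d/3\rfloor$ when $d\ge6$. The theorem also holds without resampling, so feature subsampling alone produces the gain.

\begin{corollary}\label{cor:rate}
In addition, let $d\ge11$, $B\ge n^{2/d}$ and $k=\lfloor d\log_2n/(d+2+32\gamma/5)\rfloor$. Then there is $\kappa>0$ such that
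\[
R(\hat m_{k,B})=O\big(n^{-\frac2{d+2}-\kappa}\big).
\]
\end{corollary}

Indeed, for this depth the theorem gives the bound $(\log n)^2n^{-(2+\gamma)/(d+2+32\gamma/5)}$, up to a constant. The exponent exceeds $2/(d+2)$ exactly when $d+2>64/5$.

\begin{remark}[The mechanism]
In a small cell with centre $\bar x$ and $j$th side length $w_j$, the best cut along $j$ lies at about $\bar x_j+w_j^2\rho_j(\bar x)/12$. Follow the cells containing a point $x$. To leading order, the logarithm of their $j$th side length differs from that under exact halving by the line integral $-\frac23\int\rho_j\,d\bar x_j$ along the path of their centres. If $u_j\ne0$, this integral depends on the path, and hence on the order of the cuts. We show that its distribution is spread out. The last quarter of the cuts are nearly exact halvings, so the error of a tree is locally a sum of sawtooth functions. Two independent trees typically have sawtooth functions of different frequencies, and these are almost orthogonal.
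\end{remark}

\section{Comparison with Single Trees}\label{sec:compare}

\subsection{Lower Bounds for Trees}
Parts (a) and (b) below are standard in kind; compare \citet{tan}. Part (c) concerns CART with double use of the data.

\begin{proposition}\label{prop:lower}
Assume \ref{C1} and \ref{C2}, with $\varepsilon_i\sim\mathcal N(0,\sigma^2)$ and $\sigma>0$. There is $c>0$ such that the following hold for large $n$.
\begin{enumerate}
\item If $f$ is constant on each of $K$ cells that partition $[0,1]^d$, then $\int(f-m)^2\ge cK^{-2/d}$.
\item Let $\hat m$ take means of the data over a partition into cells that is independent of the data, with value $0$ on empty cells. Then $R(\hat m)\ge cn^{-2/(d+2)}$.
\item Let $\hat m$ be a CART tree, that is, $q=d$ without resampling, with minimum leaf size $\lceil(\log n)^7\rceil$ and any data-dependent stopping or pruning rule. Then $R(\hat m)\ge c(\log n)^{-6}n^{-2/(d+2)}$.
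\end{enumerate}
\end{proposition}

By (a), every tree in the forest has error at least $ch^2$. Thus, in every dimension $d\ge3$, a large forest is polynomially better than each of its trees whenever $h$ and $\xi$ are polynomially small. For $d\ge11$, Corollary~\ref{cor:rate} shows that it is polynomially better than all the trees in (b) and (c), however they are tuned. Part (b) includes honest trees, whose partition is grown by any algorithm on a separate sample.

\subsection{A Class without Gain}
Condition~\ref{C3} cannot simply be dropped.

\begin{proposition}\label{prop:affine}
Assume \ref{C1}, \ref{C2}, $\partial_1^2m\equiv0$ and $2\le q\le d$. Fix $\omega>0$. There is $c>0$ such that $R(\hat m_{k,B})\ge ch^2$ for all $B$ and all sufficiently large $n$ and $k$ with $nh^{d+2}\ge n^\omega$.
\end{proposition}

\section{Conclusion and Outlook}\label{sec:outlook}
We have shown that Breiman's forest can converge at a strictly faster rate than single trees, and that it does so for generic smooth monotone functions. A bound obtained through Jensen's inequality therefore misses a polynomial factor. The gain requires no randomness in the cut points beyond what feature subsampling and interactions already create.

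Several questions remain. We do not know the true exponent, or whether the separation of rates holds for $3\le d\le10$. We have no corresponding result for bagging ($q=d$) under \ref{C3}. It would also be interesting to allow dependent covariates, non-monotone functions, and trees so deep that the noise determines the cuts.

\appendix
\section{Structure of the Appendix}
Appendix~\ref{app:prep} introduces two modifications of a tree, states seven lemmas and deduces Theorem~\ref{thm:main} from them. Appendix~\ref{app:proofs} proves the lemmas and then Propositions~\ref{prop:generic}, \ref{prop:lower} and \ref{prop:affine}.

\section{Preparation and Sketch of the Proof of Theorem~\ref{thm:main}}\label{app:prep}

\subsection{Notation and a Single Cut}
The constants $c,C$, and those implied by $\lesssim$, $\asymp$ and $O(\cdot)$, do not depend on $n$, $k$, the sample or the point $x$. We may assume that $n$ and $k$ are large. Otherwise the right side in Theorem~\ref{thm:main} is bounded below, and the risk is bounded by Section~\ref{app:assemble}.

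A cell has centre $\bar x$ and side lengths $w_1,\dots,w_d$. We put $\delta=\max_jw_j$ and $\wmin=\min_jw_j$. Let $L=(\log n)^3$. Call a sample \emph{typical} if $\max_i|Y_i|\le L$ and, for every cell $t$,
\begin{equation}\label{eq:typical}
\big|\#t-n|t|\big|+\Big|\sum_{X_i\in t}Y_i-n\int_tm\Big|\le L\big(\sqrt{n|t|}+1\big).
\end{equation}

\begin{lemma}\label{lem:typical}
The sample on which a tree is grown is typical with probability at least $1-n^{-4}$.
\end{lemma}

\begin{lemma}[A single cut]\label[lemma]{lem:cut}
There are $\alpha,\zeta_*>0$ such that the following holds for a typical sample and any cell with $\zeta:=L^2/(\wmin\sqrt{n|t|})\le\zeta_*$. Consider any cut that maximizes $\widehat\bS$ along coordinate $j$, and write its position as $\bar x_j+zw_j$. Then $|z|\le\frac12-\alpha$, $\widehat\bS^{1/2}\asymp w_j$, and
\[
\widehat\bS^{1/2}=\tfrac14w_j|\partial_jm(\bar x)|\big(1+O(\delta+\zeta)\big),\qquad
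z=\tfrac1{12}w_j\rho_j(\bar x)+O(w_j\delta^2+\zeta^{2/3}).
\]
If $\partial_j^2m\equiv0$, then $z=O(\zeta^{2/3})$. The same statements hold in every cell for maximizers of $\bS$, with $\zeta$ replaced by $0$.
\end{lemma}

\subsection{The Auxiliary Tree and the Halving Tree}
Fix a typical sample. In Lemmas~\ref{lem:branch}--\ref{lem:cancel}, $\PP$ and $\E$ refer only to the random sets of coordinates. The branch of a point $x$ uses one such set at each depth. Its law is therefore unchanged if all cells of depth $l$ share one set $J_l$, and we assume this in those lemmas. Let $\mathcal F_l=\sigma(J_0,\dots,J_{l-1})$ and
\[
\lambda=\xi^{-1/32},\qquad \eta=\xi^{5/16},\qquad \eta_l=2^{-(k-l)/3}\eta,\qquad k_*=\lfloor3k/4\rfloor .
\]
All of $\xi$, $\eta$ and $1/\lambda$ are polynomially small in $n$, and $k\lesssim\log n$.

Call a cell \emph{thin} if $\wmin<h/\lambda$. The \emph{auxiliary tree} is grown like the real tree, except that thin cells are cut by maximizing $\bS$. Let $t_l=t_l(x)$ be its cell of depth $l$ containing $x$, and write $\delta_l,\wmin_l,\bar x_l$ for the characteristics of this cell. Let $N_j(l)$ be the number of cuts along $j$ that lead to $t_l$, and put
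\[
U_j(l)=\log\big(2^{N_j(l)}w_j(t_l)\big),\qquad e(x)=\mu(t_k(x))-m(x).
\]
Denote by $e^\circ$ the analogue of $e$ for the real tree.

\begin{lemma}[Branches]\label{lem:branch}
In the auxiliary tree, $|U_j(l)|\le C$ for all $j$ and $l\le k$. If $t_l$ is cut along $j$, then:
\begin{enumerate}
\item $|z|\le\frac12-\alpha$ and $z=\frac1{12}w_j\rho_j(\bar x)+O(w_j\delta^2+\eta_l)$;
\item $w_j\ge c\max_{i\in J_l}w_i$ and $\ell_j(\bar x)+\log w_j\ge\max_{i\in J_l}(\ell_i(\bar x)+\log w_i)-C(\delta+\eta)$;
\item with $\Delta$ denoting the change from $t_l$ to $t_{l+1}$,
\[
\Delta U_j=-\tfrac23\rho_j(\bar x)\Delta\bar x_j+\tfrac1{72}w_j^2\rho_j(\bar x)^2+O(w_j\delta^2+\eta_l).
\]
\end{enumerate}
\end{lemma}

The \emph{halving tree} agrees with the auxiliary tree up to depth $k_*$. Below a cell $t^*$ of that depth, with centre $\bar x^*$, it always cuts at the midpoint. It chooses the coordinate $j\in J_l$ that maximizes $|\partial_jm(\bar x^*)|w_j$, taking the smallest index in case of ties. Its leaves in $t^*$ form a regular grid with some side lengths $\tilde w_1,\dots,\tilde w_d$. With $a_j$ the lower end of the $j$th side of $t^*$ and $\mathrm{saw}(y)=\frac12-(y-\lfloor y\rfloor)$, define on $t^*$
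\[
\tilde e=\sum_j\tilde e_j,\qquad
\tilde e_j(x)=\partial_jm(\bar x^*)\,\tilde w_j\,\mathrm{saw}\Big(\frac{x_j-a_j}{\tilde w_j}\Big).
\]
Thus $\tilde e(x)$ is the inner product of $\nabla m(\bar x^*)$ with the vector from $x$ to the centre of its leaf.

\subsection{Outline of the Proof}
A coordinate may go undrawn for a long time, so cells can become elongated. The next lemma limits this.

\begin{lemma}[Shape]\label{lem:shape}
Let $q\ge2$ and fix $x$. For the auxiliary tree, and likewise for the halving tree, there are adapted variables
\[
V_l\asymp(2^{l/d}\delta_l)^2+(2^{l/d}\wmin_l)^{-5}
\]
and a constant $\theta<1$ such that $\E[V_{l+1}\mid\mathcal F_l]\le\theta V_l+C$. In particular, $\E V_l\le C$ for $l\le k$.
\end{lemma}

The central step is that cell widths do not concentrate.

\begin{lemma}[Spread of the widths]\label{lem:spread}
There is $\beta=\beta(m,d,q)>0$ such that, whenever $|u_j(x)|\ge h^{1/80}$,
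\[
\sup_{y\in\mathbb R}\PP\big(|U_j(k_*)-y|\le h^{1/8}\big)\lesssim h^\beta .
\]
\end{lemma}

This yields cancellation for the halving tree. The last lemma transfers it to the auxiliary tree.

\begin{lemma}[Cancellation]\label{lem:cancel0}
There is $\gamma=\gamma(m,d,q)\in(0,1/4]$ such that $\int(\E\tilde e)^2\lesssim h^{2+\gamma}$.
\end{lemma}

\begin{lemma}[Comparison]\label{lem:cancel}
There is a random set $\mathcal B\subseteq[0,1]^d$ such that
\[
\E|\mathcal B|\lesssim\eta^{1/2}+h^{1/4},\qquad
\E\int_{\mathcal B^c}(e-\tilde e)^2\lesssim h^2(k\eta+h^{1/4}).
\]
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:main}}\label{app:assemble}
Fix a typical sample. The real and the auxiliary branch of $x$ agree up to their first thin cell, and both leaves lie in that cell. By Lemma~\ref{lem:shape},
\[
(\E\delta_l^2)^{1/2}\lesssim h2^{(k-l)/d},\qquad \PP(t_l\text{ is thin})\lesssim\lambda^{-5}2^{-5(k-l)/d}.
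\]
The Cauchy--Schwarz inequality gives, for every $x$,
\begin{equation}\label{eq:thin}
\E|e^\circ(x)-e(x)|\lesssim\sum_{l\le k}\E\big[\delta_l\1\{t_l\text{ is thin}\}\big]\lesssim h\lambda^{-5/2}.
\end{equation}
Lemma~\ref{lem:shape} also gives $\E e(x)^2+\E\tilde e(x)^2\lesssim h^2$. Hence
\[
\big(\E[(e-\tilde e)(x)\1\{x\in\mathcal B\}]\big)^2\lesssim h^2\,\PP(x\in\mathcal B).
\]
Combining these bounds with Lemmas~\ref{lem:cancel0} and \ref{lem:cancel}, we get
\begin{equation}\label{eq:bias}
\int(\E e^\circ)^2\lesssim h^2\big(\lambda^{-5}+\eta^{1/2}+k\eta+h^{1/4}+h^\gamma\big)\lesssim h^2\big(\xi^{5/32}+h^\gamma\big).
\end{equation}
Since $e^\circ$ is bounded, we also have $\E e^\circ(x)^2\lesssim\E|e^\circ(x)|\lesssim h$.

Next consider the leaf means. By \eqref{eq:typical}, $|\hat\mu(t)-\mu(t)|\lesssim L/\sqrt{n|t|}$ if $n|t|\ge16L^2$. On the other leaves this difference is $O(L)$. There are at most $2^k=h^{-d}$ leaves, so
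\begin{equation}\label{eq:var}
\sum_{\text{leaves }t}|t|\big(\hat\mu(t)-\mu(t)\big)^2\lesssim 2^kL^4/n=h^2\xi .
\end{equation}

Now let the samples be random. By Lemma~\ref{lem:typical}, convexity and the Cauchy--Schwarz inequality, trees with an atypical sample contribute $O(1/n)=O(h^2\xi)$ to the risk. The error of any other tree is the sum of $e^\circ$ and a term bounded by \eqref{eq:var}. Given all samples, the functions $e^\circ$ of different trees are independent. Their means satisfy \eqref{eq:bias} and their variances are $O(h)$. Their sum divided by $B$ therefore has expected squared norm $O(h^2(\xi^{5/32}+h^\gamma)+h/B)$. This proves the theorem. \qed

\section{Proofs}\label{app:proofs}

\subsection{Proofs of Lemmas~\ref{lem:typical}--\ref{lem:branch}}
Uniform concentration over cells goes back to \citet{wager}. The balance of population cuts was studied by \citet{klu}. The exponent $2/3$ in Lemma~\ref{lem:cut} comes from the usual cube-root argument for split points \citep{buhlmann,banerjee}.

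\begin{proof}[Proof of Lemma~\ref{lem:typical}]
Except with probability $O(n^{-5})$, all $|Y_i|$ are at most $\log n$. Truncation at this level changes $\E[Y_1\1\{X_1\in t\}]$ by less than $1/n$.

Consider first the at most $(n+1)^{2d}$ cells with corners in $n^{-1}\mathbb Z^d$. By Bernstein's inequality and a union bound, except with probability $O(n^{-5})$, they all satisfy $\#t\lesssim n|t|+\log n$, and the left side of \eqref{eq:typical} is $O((\log n)^2(\sqrt{n|t|}+1))$. For a bootstrap sample, apply Bernstein's inequality again, conditionally on the data. The summands are bounded by $\log n$ and have total variance at most $\#t(\log n)^2$, so the same bounds hold.

Any other cell differs from one of these by parts of $2d$ slabs of width $1/n$. Each slab contains $O(\log n)$ points.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cut}]
Write $w=w_j$ and $p=\frac12+z$. Let $f(y)$, $0\le y\le1$, be the average of $m$ over the cross-section of $t$ at relative position $y$ along $j$. Let $F(p)=\bS^{1/2}$ and $\widehat F(p)=\widehat\bS^{1/2}$, with $\widehat F=0$ if one side is empty.

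\emph{Population cut.} Put $K_p(y)=\min\{y/p,(1-y)/(1-p)\}$. Then
\[
F(p)=\sqrt{p(1-p)}\,\Big|\int_0^1f'K_p\Big|,\qquad \int_0^1K_p=\frac12,\qquad \int_0^1(y-\tfrac12)K_p(y)\,dy=\frac z6 .
\]
By \ref{C2}, $f'$ has constant sign, $|f'|\asymp w$, and $f'=w\,\partial_jm(\bar x)(1+O(\delta))$. Hence
\[
F(p)\asymp w\sqrt{p(1-p)},\qquad \max F=\tfrac14w|\partial_jm(\bar x)|(1+O(\delta)).
\]
For suitable $\alpha$, every $p$ with $F(p)\ge\frac12\max F$ lies in $I=[\alpha,1-\alpha]$. If $w$ exceeds a fixed constant $w_*$, the expansion of $z$ is trivial. So let $w\le w_*$ with $w_*$ small. Taylor's formula gives
\[
f'(y)=f'(\tfrac12)\big\{1+w\bar\rho(y-\tfrac12)+w^2\tau(y-\tfrac12)^2+w^3r(y)\big\},
\]
where $\tau$ and the continuous function $r$ are bounded. Here $\bar\rho=\rho_j(\bar x)+O(\delta^2)$, because the middle cross-section is centred at $\bar x$. Consequently
\[
\log F=\text{const}+\tfrac12\log(1-4z^2)+\log\big(1+w\bar\rho z/3+w^2\tau g_1(z)+w^3g_2(z)\big).
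\]
The functions $g_1,g_2$ and their first two derivatives are bounded for $p\in I$, and $g_1$ is even. Thus $(\log F)''\le-1$ on $I$, and there is a unique maximizer $p^*=\frac12+z^*$. The first-order condition gives $z^*=O(w)$, and then $z^*=w\bar\rho/12+O(w^3)$. Moreover,
\begin{equation}\label{eq:growth}
F(p^*)-F(p)\gtrsim w(p-p^*)^2,\qquad p\in I .
\end{equation}
If $f$ is affine, then $z^*=0$ and \eqref{eq:growth} holds for all $w$.

\emph{Empirical cut.} Let $N=n|t|$, let $t_1$ be the lower part of $t$, and put
\[
\varphi(p)=p\big(\mu(t_1)-\mu(t)\big),\qquad \hat p=\frac{\#t_1}{\#t},\qquad \hat\varphi(p)=\hat p\big(\hat\mu(t_1)-\hat\mu(t)\big).
\]
Then $F=|\varphi|/\sqrt{p(1-p)}$ and $\widehat F=|\hat\varphi|/\sqrt{\hat p(1-\hat p)}$. The errors $\hat p-p$ and $\hat\varphi-\varphi$ vanish at $0$ and $1$. By \eqref{eq:typical}, applied to $t$ and to a slab of $t$, their increments over an interval of length $s$ are
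\begin{equation}\label{eq:incr}
O\big(L\sqrt{s/N}+L/N\big).
\end{equation}
If $\min(p,1-p)\ge CL^2/N$ with $C$ large, this gives $\widehat F(p)=F(p)+O(L/\sqrt N)$. Otherwise one side contains $O(L^2)$ points, and both $F$ and $\widehat F$ are $O(L^2/\sqrt N)$. Thus $\sup|\widehat F-F|\lesssim\zeta w$. For small $\zeta_*$, this proves the claims on the maximal value and shows that empirical maximizers lie in $I$.

On $I$, $\hat\varphi$ has the sign of $\varphi$. So $\widehat F-F$ is a linear combination of the two errors with bounded Lipschitz coefficients, plus a remainder $O(L^2/N)$. Let an empirical maximizer be at distance $s$ from $p^*$. By \eqref{eq:growth} and \eqref{eq:incr},
\[
ws^2\lesssim L\sqrt{s/N}+L^2/N .
\]
Hence $s^2\lesssim\zeta\sqrt s+\zeta^2$, and $s\lesssim\zeta^{2/3}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:branch}]
Suppose that all $|U_j|$ are at most $C_0$ up to depth $l$. A cell of depth $i\le l$ that is not thin then satisfies
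\[
\zeta\le e^{dC_0/2}\lambda\xi^{1/2}2^{-(k-i)/2},\qquad\text{so}\qquad\zeta^{2/3}\le e^{dC_0/3}\eta_i .
\]
For large $n$, Lemma~\ref{lem:cut} applies to these cells, and their values $\zeta^{2/3}$ sum to at most $1$ along the branch. A cut along $j$ changes $U_j$ by $O(|z|)=O(w_j+\zeta^{2/3})$, with $\zeta=0$ for thin cells. It multiplies $w_j$ by at most $1-\alpha$. Thus $|U_j(l+1)|\le C(1/\alpha+1)$ with $C$ independent of $C_0$. Taking this bound as $C_0$ closes the induction. Parts (a) and (b) now follow from Lemma~\ref{lem:cut}.

For (c), let $s=1$ if the branch enters the upper part and $s=-1$ otherwise. Then
\[
\Delta\bar x_j=sw_j/4+zw_j/2,\qquad \Delta U_j=\log(1-2sz)=-2sz-2z^2+O(|z|^3).
\]
By (a), up to the stated error, $-2sz=-\frac23\rho_j\Delta\bar x_j+w_j^2\rho_j^2/36$ and $2z^2=w_j^2\rho_j^2/72$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:shape}}
In both trees $w_i\asymp2^{-N_i}$, and the chosen coordinate $j$ satisfies $N_j\le\min_{i\in J_l}N_i+C$. We use only these facts. They describe a balanced allocation process, for which exponential potentials are a standard tool \citep{peres}. We need specific exponents, namely $b_+=2\log2$ and $b_-=5\log2$.

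For a small $\epsilon>0$ and either sign, put
\[
y_i=\pm(l/d-N_i(l)),\qquad W^\pm=\epsilon^{-1}\log\sum_ie^{\epsilon y_i},\qquad \pi_i=e^{\epsilon(y_i-W^\pm)} .
\]
Then $V_l=e^{b_+W^+}+e^{b_-W^-}$ has the required order. A cut along $j$ changes $W^\pm$ by $\pm(1/d-\pi_j)+O(\epsilon)$. For the upper sign, $\pi_j\ge\max_{J_l}\pi_i-O(\epsilon)$. For the lower sign, $\pi_j\le\min_{J_l}\pi_i+O(\epsilon)$.

Since $J_l$ contains a uniformly random pair $\{i,i'\}$, the conditional mean of $e^{b_\pm\Delta W^\pm}$ is at most $e^{O(\epsilon)}\Gamma_\pm(\pi)$, where
\[
\Gamma_+(\pi)=\E e^{b_+(1/d-\max(\pi_i,\pi_{i'}))},\qquad
\Gamma_-(\pi)=\E e^{b_-(\min(\pi_i,\pi_{i'})-1/d)} .
\]
Some $y_i$ is non-positive, so $\min_i\pi_i\le e^{-\epsilon W^\pm}$. It suffices to show that $\Gamma_\pm(\pi)<1$ for all probability vectors with $\min_i\pi_i=0$. Indeed, by compactness and for small $\epsilon$, each potential then contracts in mean when $W^\pm$ is large. When it is not large, the potential remains bounded after one step.

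On the set $\pi_1\ge\dots\ge\pi_d=0$, both $\Gamma_\pm$ are convex. The extreme points are the uniform distributions on $\{1,\dots,r\}$, $1\le r<d$, so we check these.

For $\Gamma_+$, write $b=b_+$ and $s=1-r/d$. We need $P_r(1-e^{-b/r})>1-e^{-b/d}$, where
\[
P_r=\frac{r(2d-r-1)}{d(d-1)}>\frac rd(1+s)
\]
is the probability that the pair meets $\{1,\dots,r\}$. The function $e^{y/2}(1-e^{-y})/y$ increases on $(0,\infty)$. Hence
\[
\frac{1-e^{-b/r}}{1-e^{-b/d}}\ge\frac dr\,e^{-b(1/r-1/d)/2}\ge\frac dr\,2^{-s}.
\]
The claim follows from $1+s\ge2^s$ on $[0,1]$.

For $\Gamma_-$, write $b=b_-$. We need $\frac{r(r-1)}{d(d-1)}(e^{b/r}-1)<e^{b/d}-1$, which is clear for $r=1$. Let $r\ge2$. The function $(1-e^{-y})/y$ decreases, so
\[
\frac{e^{b/r}-1}{e^{b/d}-1}\le\frac dr\,e^{b(1/r-1/d)}.
\]
Since $b<4$, we have $b/y^2<1/(y-1)$ for $y>1$. Integration over $[r,d]$ gives $e^{b(1/r-1/d)}<(d-1)/(r-1)$, which proves the claim. \qed

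\subsection{Proof of Lemma~\ref{lem:spread}}
Fix $x$, $j$ and $y$. Choose $i\neq j$ that maximizes $g:=|\partial_i\rho_j(x)|$. Then $g\gtrsim h^{1/80}$.

\emph{Step 1: isolating the dependence on the order of cuts.} For a cell on the branch of $x$, put
\begin{align*}
Z&=U_j+\tfrac23\rho_j(x)(\bar x_j-x_j)+\tfrac13\partial_j\rho_j(x)(\bar x_j-x_j)^2+\Big(\frac{\rho_j(x)^2}{54}+\frac{\partial_j\rho_j(x)}{36}\Big)w_j^2,\\
H&=\sum_{i'\ne j}\partial_{i'}\rho_j(x)(\bar x_{i'}-x_{i'}).
\end{align*}
Only cuts along $j$ change $Z$. For such a cut,
\begin{align*}
\rho_j(\bar x)&=\rho_j(x)+\partial_j\rho_j(x)(\bar x_j-x_j)+H+O(\delta^2),\\
(\Delta\bar x_j)^2&=w_j^2/16+O(w_j^3+\eta_l),\qquad \Delta(w_j^2)=-\tfrac34w_j^2+O(w_j^3+\eta_l).
\end{align*}
Substituting into Lemma~\ref{lem:branch}(c) gives
\begin{equation}\label{eq:Z}
\Delta Z=-\tfrac23H\,\Delta\bar x_j+O(w_j\delta^2+\eta_l).
\end{equation}
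Note that $\sum_{l<k_*}\eta_l\lesssim2^{-k/12}\le h^{1/4}$. Also $|Z-U_j|\lesssim w_j$, so Lemma~\ref{lem:shape} gives $|Z(k_*)-U_j(k_*)|\le h^{1/8}$ except with probability $O(h^{5/4})$. It remains to bound the probability that $Z(k_*)$ lies in $T_y=[y-2h^{1/8},y+2h^{1/8}]$.

\emph{Step 2: a way to avoid $T_y$.} Fix a constant $K_0$. We claim that there is a constant $M$ with the following property. If $k/40\le l\le k/20$ and $V_l\le K_0$, then some sequence of at most $M$ further draws forces $Z(k_*)\notin T_y$, whatever the later draws are.

All sides of $t_l$ are of order $r=2^{-l/d}\in[h^{1/20},h^{1/40}]$. By Lemma~\ref{lem:branch}(b), each step cuts a side whose length is at least $c$ times that of any drawn side. It multiplies that length by a factor in $[\alpha,1-\alpha]$. Hence a coordinate that is drawn at every step is cut within a bounded number of steps.

First arrange that $|x_j-\bar x_j|\ge w_j/8$. If this fails, draw $j$ until it is cut. That cut moves $\bar x_j$ by $(\frac14+o(1))w_j$ and multiplies $w_j$ by $\frac12+o(1)$, so the inequality then holds.

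Next let $s=\max_{i'\ne j}w_{i'}$. Use draws that omit $j$ and contain both $i$ and a side of length $s$. This is possible because $2\le q\le d-1$. For any fixed $\epsilon>0$, a bounded number of these steps leads to a cell $t^\circ$ in which $s\le\epsilon w_j$ and in which the next such draw would cut $i$. In particular $w_i\ge cs$ in $t^\circ$. For the rest of this step, $s$, $w_j$, $\bar x_j$ and $Z^\circ$ refer to $t^\circ$.

Consider two continuations, for an integer $T$:
\begin{itemize}
\item[(A)] make $T$ draws that contain $j$;
\item[(B)] make the draw that cuts $i$, and then $T$ draws that contain $j$.
\end{itemize}
If $\epsilon<c\alpha^T$, all $T$ draws result in cuts along $j$. During these cuts $H$ is constant, equal to $H_A$ or $H_B$. The extra cut in (B) moves $\bar x_i$ by at least $\alpha w_i/2$, so $|H_A-H_B|\gtrsim gs$.

In all descendants of $t^\circ$ we have $|H|\le dgs$. After the $T$ cuts, the $j$th side has length at most $(1-\alpha)^Tw_j$. This length bounds the distance from the centre to $x_j$ and, up to a constant, the sum of all later $|\Delta\bar x_j|$. Summing \eqref{eq:Z}, we obtain for $*\in\{A,B\}$ and any later draws
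\[
Z(k_*)=Z^\circ-\tfrac23H_*(x_j-\bar x_j)+O\big((1-\alpha)^Tgsw_j\big)+O(r^3+h^{1/4}).
\]
The constant in the first error term does not depend on $T$ or $\epsilon$.

The main terms for (A) and (B) differ by at least $cgsw_j$. Choose $T$ so that the first error is at most a quarter of this, and then choose $\epsilon$. These choices fix $M$, and give $sw_j\gtrsim r^2$. Now $gr^2\gtrsim h^{9/80}$ and $r/g\lesssim h^{1/80}$. Thus $r^3$, $h^{1/4}$ and $h^{1/8}$ are all $o(gr^2)$. For large $k$, the possible values of $Z(k_*)$ under (A) and under (B) are therefore more than $4h^{1/8}$ apart. One of the two continuations avoids $T_y$, which proves the claim.

\emph{Step 3: repetition.} We use a weighted contraction as in \citet{hairer}. Let $I_l$ be the indicator that some continuation of $J_0,\dots,J_{l-1}$ leads to $Z(k_*)\in T_y$. It is non-increasing in $l$.

By Lemma~\ref{lem:shape}, $\E[V_{l+M}\mid\mathcal F_l]\le\theta V_l+C_1$, with $C_1$ independent of $M$. Apply Step 2 with $K_0=2C_1/(1-\theta)$. Put $p_0=\binom dq^{-M}$ and $K_1=2C_1/p_0$. For $k/40\le l\le k/20$,
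\begin{align*}
\E[I_{l+M}(V_{l+M}+K_1)\mid\mathcal F_l]&\le I_l\big(\theta V_l+C_1+K_1-p_0K_1\1\{V_l\le K_0\}\big)\\
&\le\theta_1I_l(V_l+K_1)
\end{align*}
for a constant $\theta_1<1$. To see the last step, bound the bracket by $\theta V_l+(1-p_0/2)K_1$ if $V_l\le K_0$, and by $\frac{1+\theta}2V_l+K_1$ otherwise. Iteration gives
\[
\PP(Z(k_*)\in T_y)\lesssim\theta_1^{k/(40M)},
\]
which is a positive power of $h$. \qed

\subsection{Proof of Lemma~\ref{lem:cancel0}}
It suffices to treat each $\tilde e_j$. Let primes refer to an independent sequence of draws, so that
\[
\int(\E\tilde e_j)^2=\E\int\tilde e_j\tilde e_j'.
\]
The intersections $Q=t^*\cap t^{*\prime}$ of cells of depth $k_*$ partition the cube. On each of them, $\tilde e_j$ and $\tilde e_j'$ are sawtooth functions of $x_j$ with periods $\tilde w=\tilde w_j$ and $\tilde w'=\tilde w_j'$. Let $M=\lceil h^{-\beta/3}\rceil$. Call $Q$ \emph{good} if
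\begin{enumerate}
\item $\max(\tilde w,\tilde w')\le h^{31/32}$;
\item the $j$th side of $Q$ has length at least $h^{13/16}$;
\item $|\log(\tilde w/\tilde w')-\log(\nu/\nu')|>h^{1/8}$ for all integers $1\le\nu,\nu'\le M$.
\end{enumerate}

Let $Q$ be good. Truncate the series $\mathrm{saw}(y)=\sum_{\nu\ge1}\sin(2\pi\nu y)/(\pi\nu)$ at $\nu=M$. The remainder has mean square $O(1/M)$ on any interval at least one period long. By (a) and (c), the frequencies $\nu/\tilde w$ and $\nu'/\tilde w'$ differ by at least $h^{1/8-31/32}$. By (b), the product of two retained sines therefore has average $O(h^{1/32})$ over $Q$. Hence the average of $\tilde e_j\tilde e_j'$ over $Q$ is
\[
O\big(\tilde w\tilde w'\,(M^{-1/2}+h^{1/32}\log^2M)\big).
\]

Now let $X$ be uniform and independent of the draws, and consider the box $Q$ that contains it. By Lemma~\ref{lem:shape}, (a) fails with probability $O(h^{1/16})$.

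If (b) fails, then $X_j$ is within $h^{13/16}$ of an end of the $j$th side of $t^*$ or of $t^{*\prime}$. This has probability $O(h^{13/16}\E[1/\wmin_{k_*}])=O(h^{1/16})$.

For (c), Condition~\ref{C3} gives $\PP(|u_j(X)|<h^{1/80})\lesssim h^{1/80}$. Outside this event, condition on $X$ and the primed draws. Modulo $\log2$ we have $\log(\tilde w/\tilde w')=U_j(k_*)-U_j'(k_*)$, and $U_j$ is bounded. So (c) can fail only if $U_j(k_*)$ lies in one of $O(M^2)$ given intervals of length $2h^{1/8}$. By Lemma~\ref{lem:spread}, this has probability $O(M^2h^\beta)=O(h^{\beta/3})$.

Thus the probability that $Q$ is not good is at most a constant times a positive power of $h$. Given $X$, the periods are independent, so $\E[\tilde w^2\tilde w'^2]\lesssim h^4$. We have $|\tilde e_j\tilde e_j'|\lesssim\tilde w\tilde w'$ everywhere. The Cauchy--Schwarz inequality now bounds the contributions of both kinds of boxes by $Ch^{2+\gamma}$ for some $\gamma>0$. \qed

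\subsection{Proof of Lemma~\ref{lem:cancel}}
For $i\neq j$ put
\[
D_{ij}(l)=\ell_i(\bar x_l)-\ell_j(\bar x_l)+U_i(l)-U_j(l).
\]
This quantity is bounded. The logarithm of the ratio of the scores $w_i|\partial_im(\bar x)|$ and $w_j|\partial_jm(\bar x)|$ equals $D_{ij}-(N_i-N_j)\log2$. Sum Lemma~\ref{lem:branch}(c), using that each side shrinks geometrically under its own cuts. For $l\le l'\le k$ this gives
\begin{equation}\label{eq:D}
D_{ij}(l')-D_{ij}(l)=\langle v_{ij}(\bar x_l),\bar x_{l'}-\bar x_l\rangle+O(\delta_l^2+\eta).
\end{equation}
Let $r=(\eta+h^{1/2})^{1/2}$, and let $K$ be a large constant. Define $\mathcal B$ as the union of the cells of depth $k_*$ for which
\[
\delta_{k_*}>h^{5/8}\qquad\text{or}\qquad\operatorname{dist}\big(D_{ij}(k_*),(\log2)\mathbb Z\big)\le Kr^2\ \text{ for some }i\neq j.
\]

\emph{Step 1: the volume of $\mathcal B$.} By Lemma~\ref{lem:shape}, the first alternative has probability $O(h^{1/4})$ for each $x$. Suppose that it does not occur and that the second holds for $(i,j)$. Write $v=v_{ij}$.

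Let $\tau\le k_*$ be the first depth with $\delta_\tau\le r$. By \eqref{eq:D}, $\langle v(\bar x_\tau),x-\bar x_\tau\rangle$ lies in one of $O(1)$ intervals of length $O(r^2)$, which are determined by $t_\tau$. Such points $x$ occupy a fraction of $t_\tau$ that is at most a constant times
\[
\min\Big\{1,\frac{r^2}{|v(\bar x_\tau)|\,\wmin_\tau}\Big\}\lesssim\frac r{\wmin_\tau}\cdot\frac r{|v(x')|}\qquad\text{for every }x'\in t_\tau .
\]
For the inequality, note that $v$ is Lipschitz, so either $|v(\bar x_\tau)|\ge|v(x')|/2$ or $|v(x')|\lesssim r$. For fixed draws the cells $t_\tau$ are disjoint. The expected volume in question is therefore at most
\[
Cr\int\frac{\E\big[(r/\wmin_\tau)\1\{\tau\le k_*\}\big]}{|v(x)|}\,dx .
\]
Put $y_l=r2^{l/d}$. On $\{\tau=l\}$ we have $\alpha r\le\delta_l\le r$, which also forces $y_l\ge c$. By H\"older's inequality and Lemma~\ref{lem:shape},
\[
\E\big[(r/\wmin_l)\1\{\tau=l\}\big]\lesssim y_l\,\PP(2^{l/d}\delta_l\ge\alpha y_l)^{4/5}\lesssim y_l^{-3/5}.
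\]
The sum over all $l$ with $y_l\ge c$ is bounded. By \ref{C3}, $\E|\mathcal B|\lesssim r+h^{1/4}\lesssim\eta^{1/2}+h^{1/4}$.

\emph{Step 2: the error outside $\mathcal B$.} Let $t^*$ be a cell of depth $k_*$ outside $\mathcal B$, with longest side $\delta^*\le h^{5/8}$. We first show that below $t^*$ the auxiliary and the halving tree choose the same coordinates on every branch.

Suppose that this holds before depth $l$. The halving tree compares $i$ and $j$ by the sign of $D_{ij}(k_*)-(N_i(l)-N_j(l))\log2$. This number has absolute value above $Kr^2$. By \eqref{eq:D}, $D_{ij}(l)-D_{ij}(k_*)=O(r^2)$. For large $K$, Lemma~\ref{lem:branch}(b) therefore forces the same choice at depth $l$.

In particular, the side lengths in the two trees agree up to constant factors. Let $\tilde\delta_l$ be the longest side in the halving tree. By Lemma~\ref{lem:branch}(a), each auxiliary cut is within $O(w_j^2+w_j\eta_l)$ of the midpoint of its side. A midpoint is displaced by no more than the larger displacement of the two ends. By induction, the ends of each side of an auxiliary leaf are within
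\[
A=C\Big(\delta^{*2}+\sum_{l=k_*}^{k-1}\tilde\delta_l\eta_l\Big)
\]
of two consecutive grid points of the halving tree. Since $d\ge3$, Lemma~\ref{lem:shape} gives
\[
\Big(\E\int_{\mathcal B^c}A^2\Big)^{1/2}\lesssim h^{5/4}+k\eta h .
\]

On $t^*$ we have $e(x)=\langle\nabla m(\bar x^*),\bar x_k-x\rangle+O(\delta^*\tilde\delta_k)$. If $x_j$ is more than $A$ away from the grid, the $j$th coordinates of the two leaf centres differ by at most $A$. The other points occupy a fraction $O(A/\tilde w_j)$ of $t^*$, and for them the difference is $O(\tilde w_j)$. Hence the average of $(e-\tilde e)^2$ over $t^*$ is
\[
O\big(A^2+\delta^{*2}\tilde\delta_k^2+A\tilde\delta_k\big).
\]
Integrate over $\mathcal B^c$ and take expectations. The Cauchy--Schwarz inequality gives the bound $Ch^2(k\eta+h^{1/4})$. \qed

\subsection{Proof of Proposition~\ref{prop:generic}}
Choose the coefficients of $P$ uniformly from a ball so small that the first derivatives of $f=m+P$ stay bounded away from zero. For each $x$, the derivatives of $P$ at $x$ of order at most three are a linear image of the coefficients, with determinant independent of $x$. They therefore have a bounded joint density with bounded support, uniformly in $x$.

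Write derivatives of $f$ as subscripts. The components of $u_j$ are $f_{ijj}/f_j-f_{ij}f_{jj}/f_j^2$, $i\ne j$. Those of $v_{ij}$ are
\[
\frac{f_{ii}}{3f_i}-\frac{f_{ij}}{f_j},\qquad \frac{f_{ij}}{f_i}-\frac{f_{jj}}{3f_j},\qquad \frac{f_{il}}{f_i}-\frac{f_{jl}}{f_j}\quad(l\ne i,j).
\]
Each component is affine in a derivative that occurs in no other component of the same vector, with slope bounded away from zero. So $u_j(x)$ and $v_{ij}(x)$ have bounded densities on $\mathbb R^{d-1}$ and $\mathbb R^d$, uniformly in $x$. Since $d-1\ge2$, the expectations of $1/|u_j(x)|$ and $1/|v_{ij}(x)|$ are uniformly bounded. Fubini's theorem completes the proof. \qed

\subsection{Proof of Proposition~\ref{prop:lower}}
(a) The variance of $m$ on a cell is at least the impurity decrease of any cut. By Lemma~\ref{lem:cut} it is therefore at least $c\delta^2\ge c|t|^{2/d}$. By convexity, any $K$ cells of total volume at least $1/2$ contribute at least $cK^{-2/d}$ to the error.

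(b) Condition on the partition. If $n|t|\ge1$, then
\[
\E\big[\1\{\#t\ge1\}/\#t\big]\ge\PP(\#t\ge1)^2/(n|t|)\gtrsim1/(n|t|).
\]
The mean squared error on $t$ is thus at least $c(|t|^{2/d}+1/(n|t|))\gtrsim n^{-2/(d+2)}$. If $n|t|<1$, then $\E[1/\#t\mid\#t\ge1]\ge1/2$, and the error at $x\in t$ is at least $\min\{\sigma^2/2,m(x)^2\}$. By \ref{C2}, $|m|\ge c$ on half of the cube. This proves (b).

(c) Let $n_0=\lceil(\log n)^7\rceil$, $M=\lceil(2d+2)\log_2n\rceil$ and $n_1=(2M+1)n_0$. We first show that, with probability tending to one, every cell with $N\ge n_1$ points has an admissible cut with $N\widehat\bS\ge g:=c/\log n$.

Condition on the covariates. Order the points of the cell by their first coordinate, and form $2M+1$ consecutive blocks of size $\lfloor N/(2M+1)\rfloor$. Cuts after the first $2M$ blocks are admissible. If they all have $N\widehat\bS<g$, the centred partial sums of the responses at these cuts are at most $\sqrt{gN}/2$ in absolute value. Then the sums over blocks $2i-1$ and $2i$ differ by at most $2\sqrt{gN}$ for all $i\le M$. These differences are independent Gaussian variables with variance at least $\sigma^2N/(2M+1)$. For small $c$ the probability is therefore at most $2^{-M}$. Cells cut out at most $(n+1)^{2d}$ subsets of the sample, so a union bound proves the claim.

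From now on assume this event, and that the sample is typical. Put $K_0=n^{d/(d+2)}$ and $r=Ln^{-1/(d+2)}$. Cells with $\delta>r$ satisfy $\wmin\ge c\alpha\delta$, by induction on the depth. Indeed, this bound gives $\zeta\lesssim L^{-1/2}$, so Lemma~\ref{lem:cut} applies and the leaf size constraint is inactive. The cut then divides a side of length at least $c\delta$ into parts of relative length at least $\alpha$. The children of these cells have volume at least $cr^d$. Hence there are $O(r^{-d})=O(K_0)$ cut cells with $\delta>r$.

Let $K$ be the number of cut cells with at least $n_1$ points. Suppose first that $K\le L^3K_0$. These cuts divide the cube into $K+1$ cells, each of which is a leaf or has fewer than $n_1$ points. By \eqref{eq:typical}, cells of the second kind have total volume $O((K+1)n_1/n)=o(1)$. The proof of (a) then bounds the error below by
\[
c(L^3K_0)^{-2/d}\ge cL^{-2}n^{-2/(d+2)}.
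\]

Suppose now that $K>L^3K_0$. Each cut defines a unit vector $\psi\in\mathbb R^n$ that is constant on both children, has sum zero and vanishes elsewhere. These vectors are orthonormal, and $\langle Y,\psi\rangle^2=\#t\,\widehat\bS$. Write $\mathbf m=(m(X_i))_{i\le n}$. The sum of $\langle\mathbf m,\psi\rangle^2$ over the cut cells with $\delta\le r$ is $O(nr^2)=O(L^2K_0)$. For cut cells with at least $n_1$ points, $\langle\varepsilon,\psi\rangle^2\ge g/2-\langle\mathbf m,\psi\rangle^2$. With $\bar\varepsilon_t$ the mean noise in a leaf, we get
\[
\sum_{\text{leaves }t}\#t\,\bar\varepsilon_t^2\ge\sum_\psi\langle\varepsilon,\psi\rangle^2\ge\frac g2(K-CK_0)-CL^2K_0\ge K_0 .
\]
Every leaf has $\#t\ge n_0$, so \eqref{eq:typical} gives $|t|\gtrsim\#t/n$. Also $\bar\varepsilon_t=\hat\mu(t)-\mu(t)+O(\delta)$. Therefore
\[
\int(\hat m-m)^2\gtrsim\sum_t|t|\big\{(\hat\mu(t)-\mu(t))^2+\delta(t)^2\big\}\gtrsim\frac1n\sum_t\#t\,\bar\varepsilon_t^2\ge n^{-2/(d+2)} .
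\]
In both cases the claimed bound holds on an event of probability tending to one. \qed

\subsection{Proof of Proposition~\ref{prop:affine}}
Lemmas~\ref{lem:typical}--\ref{lem:shape}, \eqref{eq:thin} and \eqref{eq:var} use neither \ref{C3} nor $q<d$. We may assume that $\partial_1m>0$. Fix a typical sample. By Lemma~\ref{lem:shape}, there is $K=\lceil k/d\rceil+O(1)$ such that $\PP(N_1(k)\le K)\ge1/2$ for all $x$. Let $\phi(x_1)$ have period $2^{-K}$ and equal $1$ and $-1$ on the first and second half of each period.

On a dyadic interval with centre $\bar x_1$ and length $2^{-N}$, the average of $(\bar x_1-x_1)\phi(x_1)$ is $2^{-K}/4$ if $N\le K$, and $0$ otherwise. By Lemma~\ref{lem:cut}, cuts of the auxiliary tree along coordinate $1$ have $z=O(\eta_l)$. As in the proof of Lemma~\ref{lem:cancel}, the ends of the first side of $t_k$ are within $A=C\sum_{l<k}\delta_l\eta_l$ of those of a dyadic interval of length $2^{-N_1(k)}$. This changes the average by $O(A)$, and $\E A\lesssim k\eta h$.

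On a leaf, $e(x)=\langle\nabla m(\bar x_k),\bar x_k-x\rangle+O(\delta_k^2)$. The terms for $j\neq1$ integrate to zero against $\phi$. Hence
\[
\E\int e\phi\ge ch-C(k\eta h+h^2).
\]
By \eqref{eq:thin}, \eqref{eq:var} and Lemma~\ref{lem:typical}, passing to the real tree and to a random sample changes this by $o(h)$. By linearity, $\E\int(\hat m_{k,B}-m)\phi\gtrsim h$ for large $n$ and $k$. The Cauchy--Schwarz inequality completes the proof. \qed

\end{document}
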